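\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\tM}{\widetilde{M}}

\begin{document}
\title[Free Product Factors That Remember Their States]{On Type III$_1$ Free Product Factors That Remember Their States}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ueda showed that a free product factor determines the topology that its modular flow induces on $\R$. We show that if this topological group has property (FH), then the factor determines the free product state itself, up to corners and a change of state on one free component. No such change is needed for free products of amenable algebras or for free Araki--Woods factors. We also prove that every free Araki--Woods factor determines the weak closure of its orthogonal representation, and that a generic one of finite multiplicity determines the representation.
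\end{abstract}

\maketitle

\section{Introduction}

Let $(M,\varphi)=(M_1,\varphi_1)\star(M_2,\varphi_2)$ be a free product of von Neumann algebras with separable preduals and faithful normal states. Call it \emph{admissible} if $M_1\neq\C\neq M_2$ and $\dim M_1+\dim M_2\geq5$. Then $M=M_d\oplus M_c$, where $M_d$ is finite dimensional and $M_c$ is a diffuse full factor \cite[Theorem 4.1]{Ue11a}. Ueda asked in \cite{Ue11b} how much of the given states can be recovered from the algebra. His main result \cite[Theorem 3.2]{Ue11b} identifies Connes' invariant $\tau(M_c)$ \cite{Co74} with the weakest topology on $\R$ for which both modular flows $\sigma^{\varphi_i}$ are continuous. Formulas of this kind are now known for amalgamated free products \cite{HI17} and $q$-Araki--Woods factors \cite{Is26}.

Houdayer, Shlyakhtenko and Vaes \cite{HSV} recovered much more than a topology when the state has a non-amenable centralizer. For an orthogonal representation $U$ of $\R$, let $\Gamma(U)$ be Shlyakhtenko's free Araki--Woods factor with its free quasi-free state \cite{Sh97}; one has $\Gamma(U\oplus U')=\Gamma(U)\star\Gamma(U')$. If the spectral measure of $U$ has an atom other than $0$ and $\Gamma(U)\cong\Gamma(V)$, then there is a state preserving isomorphism \cite[Theorem A]{HSV}. For weakly mixing $U$, however, all centralizers are amenable \cite[Corollary C]{HSV}. As far as we know, such factors have been told apart only by the $\tau$-invariant and by structural properties of the continuous core; see \cite{Sh04,HJKN}.

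We show that the $\tau$-invariant itself can force the state to be remembered. A topological group has \emph{property} (FH) if all its continuous affine isometric actions on Hilbert spaces have fixed points. Suppose that $(\R,\tau(M_c))$ has property (FH), and that $M_c$ is also the diffuse summand of a second admissible free product $(N,\psi)=(N_1,\psi_1)\star(N_2,\psi_2)$. Our main result, Theorem \ref{T-main}, says that a corner of $\psi$ is conjugate to a corner of a functional induced from $M_1$ or $M_2$. The four free components are arbitrary here. If $N_1,N_2$ are amenable, or if $(M,\varphi)$ is a free Araki--Woods factor, then a corner of $\psi$ is conjugate to a multiple of a corner of $\varphi$. For ergodic states this means that every isomorphism is state preserving up to an inner automorphism. Property (FH) holds in the almost periodic case, where $\tau(M_c)$ is precompact, and it also holds for the topology of a generic atomless spectral measure. The theorem is false without it (Proposition \ref{P-example}).

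For free Araki--Woods factors we obtain more. With no hypothesis at all, $\Gamma(U)$ determines which sequences $U_{t_n}$ converge weakly, whereas the $\tau$-invariant records only those that converge to $1$ (Theorem \ref{T-closure}). In particular, mixing is an isomorphism invariant among weakly mixing representations. If $U$ has a generic spectral measure and finite multiplicity, then $\Gamma(U)\cong\Gamma(V)$ implies $U\cong V$ (Corollary \ref{C-generic}). Thus the finite free powers of such a factor are pairwise non-isomorphic, although they share their $\tau$-invariant. This contrasts with the isomorphism of the free group factors \cite{OAI}.

The proofs use Popa's spectral gap argument \cite{Po08}, the deformations of \cite{IPP,HR11}, and the conjugacy criterion of \cite{HSV}. In \cite{HSV} spectral gap comes from the centralizer and controls the Connes cocycle at all times. Here we control the cocycle only on a $\tau$-neighborhood of $0$, and property (FH) spreads the control to $\R$.

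Given algebras have separable preduals, and given representations are strongly continuous on separable spaces. We regard the standard form $L^2(M)$ as an $M$-bimodule, and $\xi_\psi$ is the canonical vector of $\psi$. A state is \emph{ergodic} if its centralizer is trivial. An algebra other than $\C$ with an ergodic state is a type III$_1$ factor, and the modular flow is then weakly mixing \cite[Lemma 2.1]{MV}. For a free ultrafilter $\omega$ we embed $L^2(M^\omega)$ in the Hilbert space ultrapower $L^2(M)_\omega$. The modular objects of $\psi^\omega$ are the ultrapowers of those of $\psi$ \cite{AH}. Square brackets denote closed linear spans.

\section{Word Length of the Cocycle $[D\psi:D\varphi]_t$}

In this section $(M,\varphi)$ is of one of the following two kinds.
\begin{itemize}
\item[(F)] It is a free product $(M_1,\varphi_1)\star(M_2,\varphi_2)$. Put $I=\{1,2\}$, and let $\cA$ be the $*$-algebra generated by $M_1$ and $M_2$.
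\item[(AW)] It is $\Gamma(V)$. Put $I=\{0\}$ and $M_0=\C$, and let $\cA$ be the unital $*$-algebra generated by the field operators.
\end{itemize}
In both cases $\cH=L^2(M)$ is a Fock space with vacuum $\Omega=\xi_\varphi$. Let $\Lambda$ be the word length operator, $\Pi_L$ the projection onto the words of length at most $L$, and $E_i\colon M\to M_i$ the $\varphi$-preserving conditional expectation.

Fix a faithful normal positive functional $\psi$ on $M$ and a non-zero projection $e\in M_\psi$. Put
\[
u_t=[D\psi:D\varphi]_t,\qquad D_t=u_t\Delta_\varphi^{it},\qquad \xi=\psi(e)^{-1/2}e\xi_\psi .
\]
Then $(D_t)$ is a one-parameter unitary group, and
\begin{equation}\label{E-D}
D_t(x\eta y)=\sigma_t^\psi(x)(D_t\eta)\sigma^\varphi_t(y),\qquad D_t\eta=(\Delta_\psi^{it}\eta)u_t,\qquad D_t\xi=\xi u_t .
\end{equation}

Let $B$ be $M_i$ or $\C$, with $\varphi$-preserving expectation $E_B$. We write $e\psi\prec B$ if there are a faithful normal positive functional $\theta$ on $B$ and a non-zero partial isometry $v\in M$ such that
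\[
v^*v\in eM_\psi e,\qquad vv^*\in M_{\theta\circ E_B},\qquad \psi(v^*xv)=\theta\circ E_B(vv^*x)\quad(x\in M).
\]
Equivalently, $v\in Me$ and $vD_t=D_t^\theta v$ for all $t$, where $D_t^\theta=[D\theta:D\varphi|_B]_t\Delta_\varphi^{it}$. By polar decomposition, any non-zero $v\in Me$ satisfying this relation suffices. Note that $e\psi\prec\C$ means that a corner of $e\psi$ is conjugate to a multiple of a corner of $\varphi$, and that it implies $e\psi\prec M_i$.

We use the following criterion, established in the proof of \cite[Theorem 3.1]{HSV}. \emph{If $e\psi\not\prec B$, then there is a net $(t_\lambda)$ in $\R$ such that}
\begin{equation}\label{E-HSV}
E_B\big(\sigma^\varphi_{t_\lambda}(y)^*u_{t_\lambda}^*x\big)\longrightarrow0\quad\text{strongly}\qquad(x\in M,\ y\in eM).
\end{equation}
In particular, if $e\psi\not\prec\C$, then $(D_t)$ has no eigenvector in $e\cH$.

We also need the deformation $(\alpha_s)$ of a larger algebra $(\tM,\tilde\varphi)$ from \cite{IPP,HR11}. In case (F), $\tM=M\star L(\mathbb F_2)$, and $\alpha_s$ is the identity on $L(\mathbb F_2)$ and $\mathrm{Ad}\exp(\sqrt{-1}sh_i)$ on $M_i$. Here $h_1,h_2$ are the principal arguments of the two generators. In case (AW), $\tM=\Gamma(V\oplus V)$ and $\alpha_s$ is induced by the rotation of angle $s$. In both cases $\alpha_s$ preserves $\tilde\varphi$, and $L^2(\tM)\ominus\cH$ is a multiple of the coarse $M$-bimodule.

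Let $A_s$ be the unitary implementing $\alpha_s$, and $e_M$ the projection onto $\cH$. Then $e_MA_s|_\cH=\rho(s)^\Lambda$, where $\rho(s)$ is $(\sin\pi s/\pi s)^2$ in case (F) and $\cos s$ in case (AW). Hence, for $\eta\in\cH$ and $0<s<1$,
\begin{equation}\label{E-length}
\begin{split}
\|A_s\eta-\eta\|^2&=2\langle(1-\rho(s)^{\Lambda})\eta,\eta\rangle,\\
\|(1-e_M)A_s\eta\|^2&=\langle(1-\rho(s)^{2\Lambda})\eta,\eta\rangle .
\end{split}
\end{equation}
We put $\tilde\psi=\psi\circ E_M$ and extend $D_t$ to $L^2(\tM)$ as $u_t\Delta_{\tilde\varphi}^{it}$.

A bounded subset of $\cH$ is called \emph{tight} if $\Pi_L\to1$ uniformly on it. By \eqref{E-length}, it is equivalent that $A_s\to1$ uniformly on it as $s\to0$. A vector $\zeta=(\zeta_n)\in\cH_\omega$ is called tight if $\Pi_L\zeta\to\zeta$. By \eqref{E-length} and a diagonal argument, it is equivalent that $(A_{s_n}\zeta_n)=\zeta$ whenever $\lim_\omega s_n=0$.

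For $Z=\sum_ka_k\otimes b_k^\op\in M\odot M^\op$ put $Z_t\eta=\sum_ka_k\eta\,\sigma_t^\varphi(b_k)$. The first lemma is the form of the spectral gap argument that we need.

\begin{lemma}\label{L-gap}
We have $\lim_{L\to\infty}\sup_{t\in\R}\|(1-\Pi_L)Z_tD_t\xi\|\leq\|Z\|_{\min}$.
\end{lemma}
\begin{proof}
For $X\in\tM$, \eqref{E-D} gives $\|XD_t\xi\|=\|X\xi\|$ and $\|(D_t\xi)\sigma_t^{\tilde\varphi}(X)\|=\|\xi X\|$. Since $\alpha_s$ commutes with $\sigma^{\tilde\varphi}$, it follows that
\[
\varepsilon(s):=\sup_t\|(Z_t-A_s^*Z_tA_s)D_t\xi\|\longrightarrow0\qquad(s\to0).
\]
The operator $Z_t$ commutes with $e_M$ and has norm at most $\|Z\|_{\min}$ on $L^2(\tM)\ominus\cH$. By \eqref{E-length},
\[
(1-\rho(s)^{2L})^{1/2}\|(1-\Pi_L)Z_tD_t\xi\|\leq\|(1-e_M)A_sZ_tD_t\xi\|\leq\|Z\|_{\min}+\varepsilon(s).
\]
Let $L\to\infty$ and then $s\to0$.
\end{proof}

Call $S\subseteq\R$ \emph{bounding} if every continuous affine isometric action of $\R$ on a Hilbert space for which $S\cdot0$ is bounded has bounded orbits. For example, $S$ is bounding if a finite sum $S+\dots+S$ equals $\R$. This is the affine counterpart of the Kazhdan sets studied in \cite{BG}. The next lemma uses standard arguments from the theory of property (T).

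\begin{lemma}\label{L-bounding}
{\rm(1)} If $\tau$ is a group topology on $\R$ with property {\rm(FH)}, then every $\tau$-neighborhood of $0$ is bounding.

{\rm(2)} If $S$ is bounding and $\{D_t\xi\}_{t\in S}$ is tight, then $\{D_t\xi\}_{t\in\R}$ is tight.
\end{lemma}
\begin{proof}
(1) Suppose that $t\cdot0$ stays bounded on a $\tau$-neighborhood of $0$. Put $r(\eta)=\limsup_{t\to0}\|t\cdot0-\eta\|$, where limits refer to $\tau$. By the parallelogram law, $r$ has a minimizer $\eta_0$, and
$r(\eta)^2\geq r(\eta_0)^2+\frac12\|\eta-\eta_0\|^2$.
Since $\tau$ is a group topology, $\limsup_{t\to0}r(t\cdot\eta_0)\leq r(\eta_0)$. Hence $t\cdot\eta_0\to\eta_0$. The points with $\tau$-continuous orbit map therefore form a non-empty closed invariant affine subspace. It contains a fixed point by (FH).

(2) Let $\pi_s(t)\eta=(A_sD_tA_s^*\eta)u_t^*$ on $L^2(\tM)$. This is the relative modular group of $\tilde\psi\circ\alpha_{-s}$ and $\tilde\psi$. Consider its cocycle $b_s(t)=\pi_s(t)\xi-\xi$. By \eqref{E-D},
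\begin{equation}\label{E-cocycle}
\big|\,\|b_s(t)\|-\|A_sD_t\xi-D_t\xi\|\,\big|\leq\|A_s\xi-\xi\|.
\end{equation}
So $b_s\to0$ uniformly on $S\cup[-1,1]$ as $s\to0$. Suppose that the convergence is not uniform on $\R$. Then there are $s_k$ with $\|b_{s_k}\|\leq4^{-k}$ on $S\cup[-1,1]$ and $\inf_k\sup_t\|b_{s_k}(t)\|>0$. Now $\bigoplus_k2^kb_{s_k}$ is an unbounded continuous cocycle which is bounded on $S$, a contradiction. The assertion follows from \eqref{E-cocycle}.
\end{proof}

We next show that tightness forces $e\psi\prec M_i$. The idea is to locate the first letter at which a weakly null sequence of words escapes to infinity. It is related to the asymptotic orthogonality arguments of \cite{Ue11a,BH}.

Let $B(\cH)$ act unitally on a Hilbert space $\cK$ in such a way that the compact operators act as $0$. In case (F), write $\cH=L^2(M_i)\otimes\cH^{(i)}$, where $\cH^{(i)}$ is spanned by $\Omega$ and the words not starting in $M_i$. Let $Q_i$ be the projection onto the vectors of $\cK$ killed by $K\otimes1$ for all compact operators $K$ on $L^2(M_i)$. In case (AW), let $Q_0$ be the projection onto the vectors killed by all left annihilation operators.

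\begin{lemma}\label{L-Q}
{\rm(1)} $Q_i$ commutes with $M_i$, with $\Delta_\varphi^{it}$ and with $J\cA J$.

{\rm(2)} $Q_iaQ_i=E_i(a)Q_i$ for $a\in\cA$.

{\rm(3)} If $Q_i\cA\zeta=0$ for all $i\in I$, then $\Pi_L\zeta=0$ for all $L$.
\end{lemma}
\begin{proof}
(1) In case (F), the set of operators $K\otimes1$ is stable under multiplication by $M_i$ and under $\mathrm{Ad}\,\Delta_\varphi^{it}$. The right action of the other free component commutes with $K\otimes1$. That of $M_i$ does so off $L^2(M_i)\otimes\Omega$, so the commutator is compact. In case (AW), $\mathrm{Ad}\,\Delta_\varphi^{it}$ permutes the left annihilation operators, and their commutators with right field operators have rank at most one.

(2) In case (AW) this follows from the Wick formula. In case (F), let $q_i$ be the projection onto the words starting in $M_i$, so that $Q_i\leq q_i$. The space $\cA\cap\ker E_i$ is spanned by the sets $M_iwM_i$, where $w$ is a reduced word that starts and ends in the other component. For such $w$ we have $q_iwq_i=0$.

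(3) We use induction on $L$, simultaneously for all $\zeta$ satisfying the hypothesis. The operator $\Pi_0$ is compact. Let $a$ be a centered element of some $M_i$ in case (F), or a field operator in case (AW). Let $\ell_a$ be the operator which creates the letter $a\Omega$ on the left. Since $a^*-\ell_a^*$ does not decrease length, the induction hypothesis for $\zeta$ and $a^*\zeta$ gives
\[
\ell_a^*\Pi_{L+1}\zeta=\Pi_L\ell_a^*\zeta=\Pi_La^*\zeta=0 .
\]
Put $\eta=\Pi_{L+1}\zeta$. In case (AW) we get $\eta\in Q_0\cK$. In case (F) we get $q_i\eta\in Q_i\cK$, and $\eta=q_1\eta+q_2\eta$. In both cases $\|\eta\|^2=\langle\eta,\zeta\rangle=0$.
\end{proof}

A vector of $\cK$ is called \emph{left normal} if its vector functional is normal on $M$, and \emph{right normal} if it is normal on $M'$. If $T\in B(\cK)$ commutes with $J\cA J$ and $\zeta$ is right normal, then Kaplansky's density theorem gives
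\begin{equation}\label{E-right}
\|TR\zeta\|\leq\|R\|\,\|T\zeta\|\qquad(R\in M').
\end{equation}
Equality holds for unitary $R$, because $R\zeta$ is right normal too.

Call a left normal vector $\zeta$ \emph{stationary} if either its vector functional on $B(\cH)$ is $\mathrm{Ad}\,D_t$-invariant, or $\zeta$ is right normal and fixed by all $\Delta_\psi^{it}$. In both cases, using \eqref{E-D} and \eqref{E-right} in the second,
\begin{equation}\label{E-stat}
\|TD_t\zeta\|=\|T\zeta\|
\end{equation}
whenever $T$ commutes with $J\cA J$ and lies in the von Neumann algebra generated by $B(\cH)$ on $\cK$.

\begin{lemma}\label{L-stat}
If $\zeta$ is stationary and $e\psi\not\prec M_i$, then $Q_iMe\zeta=0$.
\end{lemma}
\begin{proof}
Let $y\in eM$ and $y_t=u_t\sigma_t^\varphi(y)$. Since $y_t^*D_t=\Delta_\varphi^{it}y^*$, \eqref{E-stat} gives
\[
\|Q_iy_t^*\zeta\|=\|Q_iy_t^*D_t\zeta\|=\|Q_iy^*\zeta\|\qquad(t\in\R).
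\]
It remains to show that the left side tends to $0$ along the net in \eqref{E-HSV}.

Let $\cK_i$ be the closed space of vectors in $Q_i\cK$ whose vector functional is normal on $M_i$, and let $\zeta'$ be the projection of $\zeta$ onto $[\cA\cK_i]$. For $a\in\cA$, Lemma \ref{L-Q} shows that $Q_ia(\zeta-\zeta')$ lies in $\cK_i$. It is also orthogonal to $\cK_i$, so it vanishes. Given $\varepsilon>0$, approximate $\zeta'$ within $\varepsilon$ by a finite sum $\sum_kx_k\eta_k$ with $x_k\in\cA$ and $\eta_k\in\cK_i$. Then
\[
\|Q_ia\zeta\|\leq\varepsilon\|a\|+\sum_k\|E_i(ax_k)\eta_k\|
\]
for $a\in\cA$. By normality and Kaplansky's theorem this holds for all $a\in M$. Take $a=y_{t_\lambda}^*$ and apply \eqref{E-HSV}.
\end{proof}

\begin{proposition}\label{P-tight}
Suppose that $e\psi\not\prec M_i$ for all $i\in I$.
\begin{itemize}
\item[(1)] The set $\{D_t\xi\}_{t\in\R}$ is not tight.
\item[(2)] If $z\in e(M^\omega)_{\psi^\omega}e$ and $z\xi_\psi\in\cH_\omega$ is tight, then $z\in M$.
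\end{itemize}
\end{proposition}
\begin{proof}
(1) Average the vector states of the $D_t\xi$ with an invariant mean on $\R$. The resulting state $\Phi$ on $B(\cH)$ is $\mathrm{Ad}\,D_t$-invariant and agrees with the vector state of $\xi$ on $M$. It vanishes on compact operators, since $(D_t)$ has no eigenvector in $e\cH$. Its GNS vector $\zeta=e\zeta$ is stationary. Lemmas \ref{L-stat} and \ref{L-Q}(3) give $\Phi(\Pi_L)=0$ for all $L$, which excludes tightness.

(2) Subtracting from $z$ its weak limit, we may assume that $\zeta=z\xi_\psi$ lies in $\cK=\cH_\omega\ominus\cH$. Compact operators act as $0$ on this space. The vector $\zeta=e\zeta$ is left and right normal and is fixed by $\Delta_\psi^{it}$. The same two lemmas give $\Pi_L\zeta=0$ for all $L$. Hence $\zeta=0$.
\end{proof}

\section{The Invariant $\tau(M_c)$ and Uniqueness of the Free Product State}

We keep the notation of \S2. Let $P$ be a non-amenable factor, and let $\mathcal I_P$ be the kernel of $P\otimes_{\max}P^\op\to P\otimes_{\min}P^\op$. The representation of $P\otimes_{\max}P^\op$ on $L^2(P)$ is irreducible, and it does not vanish on $\mathcal I_P$ \cite{EL}. Hence
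\begin{equation}\label{E-ideal}
[\mathcal I_P\eta]=L^2(P)\qquad(0\neq\eta\in L^2(P)).
\end{equation}
The following proposition is our substitute for a large centralizer.

\begin{proposition}\label{P-nbhd}
Let $P_1,P_2\neq\C e$ be $\sigma^\psi$-invariant unital von Neumann subalgebras of $eMe$ that are free with respect to $\psi(e)^{-1}\psi$. Assume that this state is ergodic on $P_2$. Put $P=P_1\vee P_2$, and let $\tau_P$ be the weakest topology on $\R$ for which $\Delta_\psi^{it}$ is strongly continuous on $[P\xi]$. If $e\psi\not\prec M_i$ for all $i\in I$, then $\{D_t\xi\}_{t\in O}$ is tight for some $\tau_P$-neighborhood $O$ of $0$.
\end{proposition}
\begin{proof}
Normalize $\psi(e)=1$. Since $P_2$ is diffuse, $P$ is a diffuse full factor \cite{Ue11a}, hence non-amenable. For $X\in P\otimes_{\max}P^\op$, let $X^t$ be its image in the representation on $[P\xi]$ in which $a\otimes b^\op$ acts by $\eta\mapsto a\eta\,\sigma_t^\psi(b)$. The functions $t\mapsto\langle X^t\xi,\xi\rangle$ are $\tau_P$-continuous, being uniform limits of sums of coefficients of $\Delta_\psi^{it}$ on $[P\xi]$.

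Choose non-zero centered contractions $x_j\in P_j$. The numbers
$\langle x_j^*\xi x_j,\xi\rangle=\|\Delta_\psi^{1/4}x_j\xi\|^2$
exceed $2\delta$ for some $\delta>0$. By \eqref{E-ideal} there is $X\in\mathcal I_P$ with $\|X^0\xi-\xi\|<\delta$. Let $O$ be the set of all $t$ such that
\begin{equation}\label{E-O}
\|X^t\xi-\xi\|<\delta,\qquad|\langle x_j^*\xi\,\sigma_t^\psi(x_j),\xi\rangle|>2\delta\quad(j=1,2).
\end{equation}
It suffices to show that $(D_{t_n}\xi)\in\cH_\omega$ is tight for every sequence $(t_n)$ in $O$.

Fix such a sequence. Let $\gamma=(\sigma_{t_n}^\psi)$, a $\psi^\omega$-preserving automorphism of $M^\omega$. For $\eta=(\eta_n)\in\cH_\omega$ write $\eta u=(\eta_nu_{t_n})$. We must show that $\xi u$ is tight. Consider the $P$-bimodules
\[
\cL=[P\xi\gamma(P)]\subseteq L^2(M^\omega),\qquad\cL_0=[\mathcal I_P\xi]\subseteq\cL,
\]
where $P$ acts on the right through $\gamma$. Both are invariant under the modular group of $\psi^\omega$. Hence they are invariant under the projection $\mathbb E$ onto its fixed vectors. The range of $\mathbb E$ is the $L^2$-space of the finite algebra $(M^\omega)_{\psi^\omega}$, and we view its elements as affiliated operators.

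\smallskip
\emph{Step 1. The vector $\eta u$ is tight for every $\eta\in\cL_0$.}
For $Z\in P\odot P^\op$ we have $(Z\xi)u=(Z_{t_n}D_{t_n}\xi)$. By Lemma \ref{L-gap}, this vector is within $\|Z\|_{\min}$ of the closed subspace of tight vectors. Now approximate elements of $\mathcal I_P$ by such $Z$.

\smallskip
\emph{Step 2. If $w,w'\in\mathbb E\cL_0$, then $z=w'w^*$ belongs to $L^1(eM_\psi e)$.}
Let $\lim_\omega s_n=0$. The automorphism $\alpha=(\alpha_{s_n})$ of $\tM^\omega$ preserves $\tilde\psi^\omega$, and $(A_{s_n})$ fixes $wu$ and $w'u$ by Step 1. For $x$ in the centralizer of $\tilde\psi^\omega$ we get
\[
\tilde\psi^\omega(xz)=\langle xw'u,wu\rangle=\langle\alpha(x)w'u,wu\rangle=\tilde\psi^\omega(\alpha(x)z).
\]
So $\alpha$ fixes $z$, and also the bounded element $z_0=z(1+z^*z)^{-1/2}$. Since $(s_n)$ is arbitrary, $z_0\xi_\psi$ is tight. Proposition \ref{P-tight}(2) gives $z_0\in M$.

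\smallskip
\emph{Step 3. There is $w\in\mathbb E\cL_0\cap L^2(P_2^\omega)$ with $\langle w,\xi\rangle\neq0$.}
Let $w_0$ be the projection of $\xi$ onto $\cL_0$. Then $\mathbb Ew_0=w_0$, and $\|w_0-\xi\|\leq\delta$ by \eqref{E-O}. Put
\[
w=\mathbb E\big(x_2^*w_0\gamma(x_2)\big)\in\mathbb E\cL_0 .
\]
Again by \eqref{E-O}, $|\langle w,\xi\rangle|\geq\delta$.

The algebras $P_1^\omega$ and $P_2^\omega$ are free \cite[Proposition 4]{Ue03}. So $\cL$ lies in the Fock space built from $H_j=L^2(P_j^\omega)\ominus\C\xi$, and $\mathbb E$ preserves each summand $H_{j_1}\otimes\dots\otimes H_{j_k}$. Call a vector of $H_2$ \emph{diffuse} if it lies in $L^2(P_2)$ or in $L^2(\gamma(P_2))$. Such vectors have atomless spectral measure, because $\psi$ is ergodic on $P_2$. Hence $\mathbb E$ kills every tensor with a diffuse leg.

If $a,b$ are reduced words in $P_1$ and $P_2$, then $a\xi\gamma(b)$ is a linear combination of elementary tensors in which all legs but at most one lie in some $L^2(P_j)$ or $L^2(\gamma(P_j))$. Consequently $w_0=\mathbb Ew_0$ has no component with two legs in $H_2$. Its components outside $L^2(P_2^\omega)$ therefore lie in
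\[
H_1,\qquad H_1\otimes H_2,\qquad H_2\otimes H_1,\qquad H_1\otimes H_2\otimes H_1 .
\]
On each of these spaces, the map $\eta\mapsto x_2^*\eta\gamma(x_2)$ creates the diffuse first leg $x_2^*\xi$ or the diffuse last leg $\xi\gamma(x_2)$. These components do not contribute to $w$. Thus $w\in L^2(P_2^\omega)$.

\smallskip
\emph{Step 4. We have $\xi\in\cL_0$.}
Put $w'=\mathbb E(x_1^*w\gamma(x_1))\in\mathbb E\cL_0$, and let $F\colon eM^\omega e\to P_2^\omega$ be the state preserving expectation. By freeness and \eqref{E-O},
\[
F(w')=ce,\qquad c=\langle w,\xi\rangle\,\langle x_1^*\xi\gamma(x_1),\xi\rangle\neq0 .
\]
Hence $F(w'w^*)=cw^*$. On the other hand, $F$ maps $eM_\psi e$ into $(P_2)_\psi=\C e$. By Step 2, $w$ is a non-zero multiple of $\xi$. So $\xi\in\cL_0$, and Step 1 finishes the proof.
\end{proof}

We come to the main theorem.

\begin{theorem}\label{T-main}
Let $(M,\varphi)$ be an admissible free product $(M_1,\varphi_1)\star(M_2,\varphi_2)$, or a free Araki--Woods factor {\rm(}in which case $M_c=M${\rm)}. Assume that $(\R,\tau(M_c))$ has property {\rm(FH)}. Let $(N,\psi)=(N_1,\psi_1)\star(N_2,\psi_2)$ be an admissible free product with $N_c\cong M_c$, and identify $N_c$ with $M_c$ by any isomorphism. Put $e=1_{M_c}$, and extend $\psi|_{N_c}$ to a faithful normal positive functional on $M$.
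\begin{itemize}
\item[(1)] If $(M,\varphi)$ is a free product, then $e\psi\prec M_1$ or $e\psi\prec M_2$.
\item[(2)] If $(M,\varphi)$ is a free Araki--Woods factor, or if $N_1$ and $N_2$ are amenable, then $e\psi\prec\C$. If in addition the two given states are ergodic, then $\psi=\varphi\circ\mathrm{Ad}\,v$ for a unitary $v\in M$.
\end{itemize}
\end{theorem}
\begin{proof}
We first show that $e\psi\prec M_i$ for some $i\in I$. This proves (1), and it gives $e\psi\prec\C$ in case (AW). Suppose the contrary. We apply the preceding results to a suitable projection $f\leq e$ in $M_\psi$, with $\xi=\psi(f)^{-1/2}f\xi_\psi$. By Proposition \ref{P-tight}(1), it suffices to choose $f$ so that $\{D_t\xi\}_{t\in\R}$ is tight.

Assume first that for some $j$, say $j=2$, there is a minimal projection $f$ of $(N_j)_{\psi_j}$ which is not minimal in $N_j$. Then $\psi$ is ergodic on $P_2=fN_2f\neq\C f$. So $P_2$ is diffuse, and $f\in N_c$. Put $P_1=f(N_1\vee\{f\}'')f$. It differs from $\C f$, since $fxf$ is non-zero and centered for every non-zero centered $x\in N_1$. The algebras $N_1\vee\{f\}''$ and $N_2$ are free with amalgamation over $\{f\}''$, so $P_1$ and $P_2$ are free. Proposition \ref{P-nbhd} gives tightness on a $\tau_P$-neighborhood $O$ of $0$. By Ueda's formula \cite[Theorem 3.2]{Ue11b} for $N$, the set $O$ is a $\tau(M_c)$-neighborhood of $0$. Lemma \ref{L-bounding} gives tightness on $\R$.

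If there is no such projection, then each $N_j$ is finite dimensional or has an infinite dimensional centralizer. Let $N_j^0$ be $N_j$ in the first case and the centralizer in the second. Then $N_1^0\star N_2^0$ is admissible and its states are almost periodic. By \cite[Lemma 2.1 and Theorem 2.2]{Ue11b}, the centralizer $C$ of its diffuse summand is a II$_1$ factor with $C'\cap C^\omega=\C$. Let $f\leq e$ be the unit of $C$. By \eqref{E-ideal}, for each $\varepsilon>0$ there is $Z\in C\odot C^\op$ with $\|Z\|_{\min}<\varepsilon$ and $\|Z_0\xi-\xi\|<\varepsilon$. Since $C\subseteq M_\psi$, we have $Z_tD_t\xi=(Z_0\xi)u_t$. Lemma \ref{L-gap} now gives tightness on $\R$. This proves the first assertion.

\smallskip
Next let $(M,\varphi)$ be a free product and let $N_1,N_2$ be amenable. By (1) we may assume that $e\psi\prec M_1$. Suppose that $e\psi\not\prec\C$. Take a maximal family $(v_k,\theta_k)$ witnessing $e\psi\prec M_1$ for which the projections $v_k^*v_k$ are orthogonal. Put $q=\sum_kv_k^*v_k$. Then $q=e$ or $(e-q)\psi\not\prec M_1$. The set
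\[
\mathcal N=\{x\in M_c: v_kx(e-q)=0\text{ and }v_kxv_l^*\in M_1\text{ for all }k,l\}
\]
is a $\sigma$-weakly closed algebra. We shall show that it contains $eN_1$ and $eN_2$. Then $\mathcal N=M_c$, so $p=v_kv_k^*$ satisfies $pMp\subseteq M_1$. This is a contradiction: $p$ then lies in $M_1$, and $pbp$ is a non-zero element of $\ker E_1$ for every non-zero centered $b\in M_2$.

On $L^2(M_1)\otimes\cH^{(1)}$ we have $D_t^{\theta_k}=d_t^k\otimes\Delta_\varphi^{it}$, where $d^k$ is the relative modular group of $\theta_k$ and $\varphi_1$. Let $r_k\in M_1$ be the supremum of the left supports of the eigenvectors of $d^k$. For such an eigenvector $\eta$ we have $v_k^*\eta=0$, since $(D_t)$ has no eigenvector in $e\cH$. Therefore
\begin{equation}\label{E-r}
r_kv_k=0 .
\end{equation}

Let $x\in M_c$ be an eigenoperator of $\sigma^\psi$. Then $v_kx(e-q)$ intertwines $D_t$ and $D_t^{c\theta_k}$ for some $c>0$, so it vanishes by maximality. The vector $v_kxv_l^*\xi_{\theta_l\circ E_1}$ is zero or an eigenvector for the relative modular group of $\theta_k\circ E_1$ and $\theta_l\circ E_1$. This group preserves $L^2(M_1)$. On the complement $L^2(M_1)\otimes(\cH^{(1)}\ominus\C\Omega)$ it is the tensor product of $d^k$ with another unitary group, so its eigenvectors there lie in the range of $r_k$. By \eqref{E-r}, our vector lies in $L^2(M_1)$. Hence $x\in\mathcal N$. In particular, $\mathcal N$ contains $e$ times the atomic summand of $N_j$, and it contains the unit $g\leq e$ of the diffuse summand of $N_j$.

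It remains to treat $gN_j$. This is a direct sum of an algebra with diffuse center and of injective factors not of type I. The latter absorb the hyperfinite II$_1$ factor tensorially. So $gN_j$ has a weakly null centralizing sequence of unitaries $(y_n)$. The vector $\zeta=(y_n\xi_\psi)\in\cK=\cH_\omega\ominus\cH$ is right normal and stationary, and
\begin{equation}\label{E-isom}
\|a\zeta\|=\|ag\xi_\psi\|\qquad(a\in M).
\end{equation}
Apply \eqref{E-stat} to $T=(K\otimes1)v_k$, with $K$ compact on $L^2(M_1)$. It shows that the functional $K\mapsto\langle(K\otimes1)v_k\zeta,v_k\zeta\rangle$ is $\mathrm{Ad}\,d_t^k$-invariant. Its density matrix is thus supported on eigenvectors of $d^k$, and so it vanishes by \eqref{E-r}. This means that $Q_1v_k\zeta=v_k\zeta$. Also $Q_1M(e-q)\zeta=0$ by Lemma \ref{L-stat}.

Let $x\in gN_j$ be analytic for $\sigma^\psi$. Since $(y_n)$ is central, $x\zeta\in M'\zeta$. By \eqref{E-right} with $T=1-Q_1$, we get $Q_1v_kx\zeta=v_kx\zeta$. Lemma \ref{L-Q}(2) extends to $a\in M$ on left normal vectors of $Q_1\cK$. Hence
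\[
v_kx\zeta=\sum_lQ_1v_kxv_l^*v_l\zeta=\sum_lE_1(v_kxv_l^*)v_l\zeta .
\]
By \eqref{E-isom}, $v_kx\xi_\psi=\sum_lE_1(v_kxv_l^*)v_lg\xi_\psi$. Recall that $g\in\mathcal N$. Multiplying on the right by $e-q$ gives $v_kx(e-q)=0$. Multiplying on the right by $v_m^*$, and using $\xi_\psi v_m^*=v_m^*\xi_{\theta_m\circ E_1}$, gives $v_kxv_m^*\in M_1$. So $gN_j\subseteq\mathcal N$, as required. Hence $e\psi\prec\C$.

Finally, if both states are ergodic, then a partial isometry witnessing $\psi\prec\C$ has both supports equal to $1$.
\end{proof}

Let $R_\infty$ be the amenable type III$_1$ factor. Ueda proved that a free product of copies of $R_\infty$ with weakly mixing states, \emph{taken together with its free product state}, determines the given states \cite{Ue16}. A free product of ergodic states is ergodic. So Theorem \ref{T-main} allows us to forget the free product state.

\begin{corollary}\label{C-amenable}
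Let $\varphi_1,\varphi_2,\psi_1,\psi_2$ be ergodic states on $R_\infty$. Suppose that $(R_\infty,\varphi_1)\star(R_\infty,\varphi_2)$ and $(R_\infty,\psi_1)\star(R_\infty,\psi_2)$ are isomorphic as von Neumann algebras, and that their $\tau$-invariant has property {\rm(FH)}. Then, up to reordering, $(R_\infty,\varphi_i)\cong(R_\infty,\psi_i)$ for $i=1,2$. \qed
\end{corollary}

\section{Free Araki--Woods Factors $\Gamma(U)$}

Let $(M,\varphi)=\Gamma(V)$. Suppose that $M$ is identified with $\Gamma(U)$ by an arbitrary isomorphism, and let $\psi$ be the free quasi-free state of $\Gamma(U)$. We use \S2 in case (AW), with $e=1$. By a \emph{diffuse coefficient} of $U$ we mean a function $f(t)=\langle U_t\eta,\eta\rangle$, where $\eta$ is a unit vector in the complexified space whose spectral measure is atomless. Let $p_t$ be the rank one projection onto $\C D_t\xi_\psi$.

\begin{lemma}\label{L-rankone}
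For every diffuse coefficient $f$ of $U$ and every $\varepsilon>0$, there is $Z\in M\odot M^\op$ with $\|Z\|_{\min}<\varepsilon$ and $\sup_t\|Z_t-f(t)p_t\|<\varepsilon$.
\end{lemma}
\begin{proof}
In this proof only, we view $\cH$ as the Fock space of $U$. Its vacuum is $\xi_\psi$, and $\ell$ and $r$ denote its left and right creation operators. We choose signs so that $\Delta_\psi^{it}=\bigoplus_nU_t^{\otimes n}$, and we write $S$ for the Tomita operator.

Approximating $f$ uniformly, we may assume that $\eta$ has bounded spectral support. Partition a symmetric interval containing this support into $m$ symmetric Borel sets of equal mass. Let $\eta=\sum_k\eta_k$ be the corresponding decomposition. Each of the families $(\eta_k)$, $(S\eta_k)$, $(S^*\eta_k)$ is orthogonal and consists of vectors of norm $O(m^{-1/2})$.

Put $a_k=\ell(\eta_k)^*+\ell(S\eta_k)\in M$. Let $b_k\in M$ be the element whose right action is $r(\eta_k)+r(S^*\eta_k)^*$. The right action of $\sigma_t^\psi(b_k)$ is $R_{k,t}=r(U_t\eta_k)+r(U_tS^*\eta_k)^*$. Since $[\ell(\eta_k)^*,R_{k,t}]=\langle U_t\eta_k,\eta_k\rangle p_0$, we have
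\[
\sum_ka_kR_{k,t}=f(t)p_0+\sum_k\ell(S\eta_k)R_{k,t}+\sum_kR_{k,t}\ell(\eta_k)^* .
\]
For orthogonal vectors $\zeta_k$ and any operators $T_k$, one has
$\|\sum_k\ell(\zeta_k)T_k\|^2\leq\sum_k\|\zeta_k\|^2\|T_k\|^2$.
So the last two sums have norm $O(m^{-1/2})$, uniformly in $t$. The same inequality shows that $Z=\sum_ka_k\otimes b_k^\op$ satisfies $\|Z\|_{\min}=O(m^{-1/2})$. Finally, right multiplication by $u_t$ conjugates $\sum_ka_kR_{k,t}$ to $Z_t$ and $p_0$ to $p_t$.
\end{proof}

\begin{theorem}\label{T-closure}
Let $U,V$ be any orthogonal representations with $\Gamma(U)\cong\Gamma(V)$. For every sequence $(t_n)$ in $\R$, the sequence $U_{t_n}$ converges weakly if and only if $V_{t_n}$ does. If $U$ and $V$ are weakly mixing, then $U_{t_n}\to0$ if and only if $V_{t_n}\to0$.
\end{theorem}
\begin{proof}
By symmetry we assume that $V_{t_n}$ converges weakly. Then so does $\Delta_\varphi^{it_n}$. If the spectral measure of $U$ has an atom other than $0$, there is a state preserving isomorphism \cite[Theorem A]{HSV}, and we are done. Otherwise $U$ is the sum of a trivial and a weakly mixing representation. It then suffices to show that $f(t_n)$ converges for every diffuse coefficient $f$. We show that $f_\omega=\lim_\omega f(t_n)$ does not depend on the free ultrafilter $\omega$.

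Make $\cH_\omega$ an $M$-bimodule by $a\cdot(\eta_n)\cdot b=(a\eta_n\sigma_{t_n}^\varphi(b))$, and put $\cL_\omega=[M\cdot\Omega\cdot M]$. The isomorphism class of $\cL_\omega$ does not depend on $\omega$, since
\[
\langle a\cdot\Omega\cdot b,\Omega\rangle=\lim_n\langle\Delta_\varphi^{it_n}(\Omega b),a^*\Omega\rangle .
\]
Choose $Z^{(m)}$ by Lemma \ref{L-rankone} with $\varepsilon=1/m$. On $\cH_\omega$ these elements converge in norm to $f_\omega$ times the projection onto $\zeta=(D_{t_n}\xi_\psi)$. We claim that $\zeta\in\cL_\omega$ if $f_\omega\neq0$. Granting this, $f_\omega$ is always the trace of $\lim_mZ^{(m)}|_{\cL_\omega}$, and hence is independent of $\omega$. If $V_{t_n}\to0$, then $\cL_\omega$ is the coarse bimodule and this limit is $0$. That gives the second assertion.

Suppose that $f_\omega\neq0$ and $\zeta\notin\cL_\omega$. Since $\cL_\omega$ reduces each $Z^{(m)}$, we have $\zeta\in\cK:=\cH_\omega\ominus\cL_\omega$. Let $\ell(\eta)$ denote the left creation operators on the Fock space of $V$. The commutator of $\ell(\eta)$ or $\ell(\eta)^*$ with the right action of a field operator is a multiple of the projection onto $\Omega$. As $\cL_\omega=[\cH\cdot\cA]$, it follows that $\cK$ reduces each $\ell(\eta)$. It also follows that on $\cK$ these operators commute with the right action of $\cA$.

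Let $\mathcal T$ be the von Neumann algebra generated by the $\ell(\eta)$ on $\cK$. It is injective, because the Cuntz--Toeplitz algebra is nuclear; this observation also underlies the proof of property (AO) in \cite[Appendix C]{HI15}. Hence the multiplication map on $\mathcal T\odot\mathcal T'$ is contractive for the minimal norm \cite{Co76,EL}. The normal part of the left action of $\cA$ on $\cK$ is cut out by a central projection of the von Neumann algebra it generates. So this part extends to a normal homomorphism $M\to\mathcal T$. In the same way, the right action gives a normal homomorphism $M^\op\to\mathcal T'$.

The vector $\zeta$ implements $\psi$ for both the left and the right action. So the two homomorphisms agree with the given actions on $[M\cdot\zeta\cdot M]$. Therefore $\|Z^{(m)}\zeta\|\leq\|Z^{(m)}\|_{\min}\to0$, which contradicts $f_\omega\neq0$.
\end{proof}

Interlacing $(t_n)$ with the zero sequence shows that Theorem \ref{T-closure} contains the invariance of the topology induced by $U$. Lemma \ref{L-rankone} also lets us weaken the hypothesis of Theorem \ref{T-main}.

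\begin{theorem}\label{T-AW}
Let $U$ be weakly mixing. Suppose that $\{t:|f(t)|\geq\delta\}$ is bounding for some diffuse coefficient $f$ of $U$ and some $\delta>0$. This holds if a non-zero subrepresentation of $U$ induces a topology with property {\rm(FH)} on $\R$. Then, for any $V$, every isomorphism $\Gamma(U)\to\Gamma(V)$ preserves the free quasi-free states after composition with an inner automorphism.
\end{theorem}
\begin{proof}
The sufficient condition follows from Lemma \ref{L-bounding}(1). Lemmas \ref{L-gap} and \ref{L-rankone} give
\[
\lim_{L\to\infty}\sup_t|f(t)|\,\|(1-\Pi_L)D_t\xi_\psi\|=0 .
\]
By Lemma \ref{L-bounding}(2) and Proposition \ref{P-tight}(1), $\psi\prec\C$. Let $v$ be a witness. Since $\psi$ is ergodic, $v^*v=1$ and $vv^*$ is minimal in $M_\varphi$. If $V$ had a non-zero finite dimensional subrepresentation, then $M_\varphi$ would be diffuse by \cite[Lemma 2.1]{Ue11b}. So $V$ is weakly mixing, $M_\varphi=\C$, and $v$ is unitary.
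\end{proof}

Call an atomless probability measure $\mu$ on $(0,\infty)$ a \emph{Kronecker measure} if the characters $x\mapsto e^{itx}$ are dense in $L^0(\mu,\mathbb T)$ for convergence in measure. It is classical that such measures are weakly generic. Indeed, for a continuous unimodular function $g$ and $\varepsilon>0$, the condition $\inf_t\|e^{itx}-g\|_{L^2(\mu)}<\varepsilon$ is open. By Kronecker's theorem it holds on the dense set of measures with finite rationally independent support. Countably many such conditions suffice, and the atomless measures form a dense $G_\delta$ set.

Let $U_{\mu,m}$ be the orthogonal representation whose spectral measure is the symmetrization of $\mu$ and whose multiplicity function is $m$.

\begin{corollary}\label{C-generic}
Let $\mu$ be a Kronecker measure and $U=U_{\mu,m}$. The topology induced by $U$ has property {\rm(FH)}. If $m$ is finite almost everywhere, then for every orthogonal representation $V$,
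\[
\Gamma(U)\cong\Gamma(V)\quad\Longleftrightarrow\quad U\cong V .
\]
In particular, the free powers $\Gamma(U_{\mu,1})^{\star n}$, $n=1,2,\dots$, are pairwise non-isomorphic.
\end{corollary}
\begin{proof}
Let $O$ be a neighborhood of $0$ for the topology induced by $U$. Every character $e^{itx}$ has a measurable $k$-th root that is uniformly within $\pi/k$ of $1$. Take $k$ large, depending only on $O$, and approximate this root by a character $e^{it'x}$. We can arrange that $t'\in O$ and $t-kt'\in O$. So $\R$ is a sum of $k+1$ copies of $O$. Hence all continuous affine isometric actions have bounded orbits, and (FH) follows.

Suppose that $\Gamma(U)\cong\Gamma(V)$. From now on we complexify all representations. By Theorem \ref{T-AW},
\begin{equation}\label{E-Fock}
\bigoplus_{k\geq1}U^{\otimes k}\cong\bigoplus_{k\geq1}V^{\otimes k}.
\end{equation}
Write $U_t=e^{itX}$. Since $\mu$ is atomless, the unimodular functions are weak$^*$ dense in the unit ball of $L^\infty(\mu)$. So the weak closure of $\{U_t\}$ contains $h(X)$ for every Borel function $h$ with $|h|\leq1$ and $h(-x)=\overline{h(x)}$.

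In particular, $U_{t_n}\to\frac12$ weakly for some sequence $(t_n)$, and then $U_{t_n}^{\otimes k}\to2^{-k}$. The copy of $V$ in the left side of \eqref{E-Fock} reduces the limit operator. Hence $V=\bigoplus_kV_k$, with $V_k$ contained in $U^{\otimes k}$. Comparing the $2^{-k}$-eigenspaces of the limit operator on the two sides of \eqref{E-Fock} gives
\[
U^{\otimes k}\cong\bigoplus_{j\geq1}\ \bigoplus_{k_1+\dots+k_j=k}V_{k_1}\otimes\dots\otimes V_{k_j}.
\]
Thus $V_1\cong U$, and for $k\geq2$ the representation $U^{\otimes k}$ contains a copy of $U^{\otimes k}\oplus V_k$.

The von Neumann algebra generated by $U^{\otimes k}$ contains all the operators $h(X)^{\otimes k}$. By polarization it contains all bounded symmetric functions of the $k$ spectral variables. Its commutant is therefore a direct integral of matrix algebras of size $k!\,m(x_1)\cdots m(x_k)$, and so it is finite. Hence $V_k=0$ for $k\geq2$, and $V\cong U$. The converse is clear.
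\end{proof}

Quasi-free states of the CAR algebra whose one-particle modular generator has a Kronecker spectral measure give examples for Corollary \ref{C-amenable}.

One might hope that the state is always remembered up to corners. The next example disproves this, and shows that (FH) cannot be removed from Theorem \ref{T-main}. It uses Shlyakhtenko's operator-valued Fock space \cite{Sh99}.

\begin{proposition}\label{P-example}
Let $\lambda$ be the regular representation of $\R$, and let $(M,\varphi)=L^\infty[0,1]\star\Gamma(\lambda)=\Gamma(\mathbf 1\oplus\lambda)$. There is an automorphism $\beta$ of $M$ such that $\psi=\varphi\circ\beta$ satisfies $\psi\not\prec\C$.
\end{proposition}
\begin{proof}
Realize $\cH$ as $\bigoplus_{n\geq0}L^2([0,1]\times(\R\times[0,1])^n)$, with variables $(x_0,p_1,x_1,\dots,p_n,x_n)$. Here $L^\infty[0,1]$ acts in the variable $x_0$, and $\Delta_\varphi$ is multiplication by $\exp\sum_jp_j$. For a bounded kernel $k(x,p,y)$ with bounded support, put
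\begin{align*}
(L(k)F)(x_0,p_1,x_1,\dots)&=k(x_0,p_1,x_1)F(x_1,\dots),\\
k^\sharp(x,p,y)&=e^{-p/2}\,\overline{k(y,-p,x)}.
\end{align*}
The algebra $M$ is generated by $L^\infty[0,1]$ and the operators $L(k)+L(k^\sharp)^*$. Indeed, this holds for product kernels by definition, and the other kernels give strong limits of linear combinations of these.

Let $h(x)=\frac12+x$ and $c(x,y)=\log h(x)-\log h(y)$. Repeat the construction with the measure $h\,dx$. This gives a pair $(M^h,\varphi^h)\cong(M,\varphi)$ acting on a space $\cH^h$. Define a unitary $Y\colon\cH^h\to\cH$ by
\[
(YF)(x_0,p_1,x_1,\dots)=\prod_{j=0}^nh(x_j)^{1/2}\;F\big(x_0,p_1+c(x_0,x_1),x_1,p_2+c(x_1,x_2),\dots\big).
\]
It commutes with $L^\infty[0,1]$ and carries $L(k)$ to $L(\tilde k)$, where
\[
\tilde k(x,p,y)=h(x)^{1/2}k(x,p+c(x,y),y).
\]
Substitution shows that $k\mapsto\tilde k$ is a bijection commuting with $\sharp$. Hence $YM^hY^*=M$. Since $Y$ sends the vacuum to $h^{1/2}\Omega$, the state $\psi=\varphi(h\,\cdot\,)$ has the form $\varphi\circ\beta$.

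The corresponding $D_t$ is multiplication by $\exp\big(it(\log h(x_0)+\sum_jp_j)\big)$, which has no eigenvector. A witness $v$ of $\psi\prec\C$ would give the eigenvector $v^*\Omega$.
\end{proof}

\section{Concluding Remarks}

Beyond the topology computed in \cite{Ue11b}, we have shown that the factor determines
\begin{itemize}
\item the free product state, up to corners and a change of state on one component, for arbitrary admissible free products with property (FH) (Theorem \ref{T-main}(1));
\item the state up to corners, under the same hypothesis, for free products of amenable algebras and for free Araki--Woods factors (Theorem \ref{T-main}(2));
\item the weak closure of the representation, for all free Araki--Woods factors (Theorem \ref{T-closure});
\item the representation itself, for a generic spectral measure and finite multiplicity (Corollary \ref{C-generic}).
\end{itemize}

Two questions remain. First, Proposition \ref{P-example} concerns the usual topology, and we do not know whether every $\tau$-invariant without property (FH) admits such an example. Second, we do not know whether the measure class of $\bigoplus_{n\geq0}U^{\otimes n}$ is an invariant of $\Gamma(U)$ for every $U$. Theorem \ref{T-AW} proves this for all weakly mixing $U$ that contain $U_{\mu,1}$ for some Kronecker measure $\mu$. This class includes factors whose $\tau$-invariant is the usual topology. For mixing $U$ the sets $\{|f|\geq\delta\}$ are compact, so Theorem \ref{T-AW} does not apply.

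\end{document}
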